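# The optimal convergence rate in periodic homogenization of convex fully nonlinear elliptic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the Dirichlet problem for $F(D^2u^\varepsilon,x/\varepsilon)=f$ converge to the homogenized solution at the optimal rate $O(\varepsilon)$ whenever $F$ is convex and uniformly elliptic. The result holds in every dimension and for every ellipticity ratio. It requires no differentiability of $F$ and no extra regularity of the homogenized solution. Lower-order terms are allowed.

## 1. Introduction

Let $n\ge2$. Consider

$$F(D^2u^\varepsilon,Du^\varepsilon,u^\varepsilon,x,x/\varepsilon)=0\ \text{ in }\Omega,\qquad u^\varepsilon=g\ \text{ on }\partial\Omega, \tag{1.1}$$

where $F(M,p,t,x,y)$ is uniformly elliptic and $\mathbb Z^n$-periodic in $y$. Evans [E1] proved that $u^\varepsilon$ converges uniformly to the solution of an effective problem

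$$\bar F(D^2\bar u,D\bar u,\bar u,x)=0\ \text{ in }\Omega,\qquad \bar u=g\ \text{ on }\partial\Omega. \tag{1.2}$$

We determine the rate of convergence for convex operators.

### Previous results

- For linear equations the rate is $O(\varepsilon)$. Guo, Tran and Yu [GTY] proved that it is generically optimal. An explicit example is in [ST1].
- For convex equations, Camilli and Marchi [CM] and Marchi [M] proved a rate $O(\varepsilon^\sigma)$. The exponent $\sigma\in(0,1)$ is tied to the Evans–Krylov exponent. Caffarelli and Souganidis [CS] obtained an algebraic rate with an unspecified exponent without convexity.
- Kim and Lee [KL1] obtained higher-order expansions, and hence the rate $O(\varepsilon)$, for *smooth* concave operators. Their constants depend on higher derivatives of $F$.
- Recently, Sprekeler and Tran [ST2] proved an error estimate for Bellman and Isaacs equations under a Cordes condition with sufficiently large parameter. Linear and higher rates for Monge–Ampère and $k$-Hessian equations, which are smooth and have divergence structure, are in [CGLWZ, JLTT1, JLTT2].

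A Bellman operator is in general only Lipschitz in $M$, and the available estimate for $\bar u$ is in $C^{2,\bar\alpha}$ with $\bar\alpha$ small. The two-scale expansion then does not give the rate $O(\varepsilon)$. To my knowledge the optimal rate was unknown even for the equation

$$\max\{A^1(x/\varepsilon):D^2u^\varepsilon,\ A^2(x/\varepsilon):D^2u^\varepsilon\}=f$$

with smooth data.

### Results

Let $\Omega$ be a bounded $C^{2,\alpha}$ domain and let $\|g\|_{C^{2,\alpha}(\bar\Omega)}\le K$, where $0<\alpha<1$. We assume the following for all $x,x',y,y'\in\mathbb R^n$.

**(F1)** $F$ is $\mathbb Z^n$-periodic in $y$, nonincreasing in $t$, and
$$\lambda\operatorname{tr}N\le F(M+N,p,t,x,y)-F(M,p,t,x,y)\le\Lambda\operatorname{tr}N\qquad\text{for }N\ge0 .$$

**(F2)** $|F(0,0,0,x,y)|\le K$, and
$$|F(M,p,t,x,y)-F(M,p',t',x',y)|\le K\big(|p-p'|+|t-t'|+(1+|p|+|t|)|x-x'|\big).$$

**(F3)** For each $T\ge1$, the function $F+KT(|p|^2+t^2+|x|^2)$ is convex in $(M,p,t,x)$ on $\{|p|+|t|\le T\}$.

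**(F4)** $|F(M,p,t,x,y)-F(M,p,t,x,y')|\le K_0(1+|M|+|p|+|t|)|y-y'|^\gamma$ for some $K_0,\gamma>0$.

These assumptions cover $F(M,y)-f(x)$ for every convex, uniformly elliptic, periodic $F$ satisfying (F4) and every $f\in C^{1,1}$. They also cover the Bellman operators

$$\sup_\iota\big\{A^\iota(y):M+b^\iota(x,y)\cdot p-c^\iota(x,y)t-f^\iota(x,y)\big\},\qquad c^\iota\ge0,$$

with coefficients that are $C^{1,1}$ in $x$ and Hölder in $y$, uniformly in $\iota$.

**Theorem 1.** *Under (F1)–(F4),*
$$\|u^\varepsilon-\bar u\|_{L^\infty(\Omega)}\le C\varepsilon\qquad\text{for all }\varepsilon>0 .$$
*The constant depends only on $n,\lambda,\Lambda,K,\alpha,\Omega,K_0,\gamma$. If $F$ does not depend on $p$, it is independent of $K_0$ and $\gamma$.*

By [GTY], the exponent cannot be improved.

**Corollary 2.** *Suppose also that $F+t$ is nonincreasing in $t$. Then the bounded solutions of the equations in (1.1) and (1.2) on $\mathbb R^n$ satisfy $\|u^\varepsilon-\bar u\|_{L^\infty(\mathbb R^n)}\le C\varepsilon$.*

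Assumption (F2) excludes second-order coefficients that depend on the slow variable $x$. We make no claim in that case, or for operators that are neither convex nor concave in $M$.

### Method

We start from the idea of Kim and Lee [KL2], which extends the compactness method of Avellaneda and Lin [AL]. Recentering a periodic operator at a corrected quadratic polynomial produces another periodic operator. Its regularity may be much worse, but the compactness argument uses only the ellipticity constants and the effective operator.

In Section 3 this gives a $C^{1,1}$ estimate up to the boundary, uniformly in $\varepsilon$ and under smoothing of $F$. The boundary estimate in [KL2] requires $F$ to be $C^{1,1}$ in $M$. We remove that requirement for convex $F$.

The $C^{1,1}$ estimate bounds the second differences of $u^\varepsilon$ along the period lattice. By convexity, they are supersolutions of the linearized equation up to a bounded error, as in Caffarelli and Li [CL]. Testing against the Green measure of the linearized operator gives an integral bound that substitutes for a bound on third derivatives. Finally we differentiate in $\varepsilon$, as in the nonlinear adjoint method [E2, T]. A scaling identity turns the integral bound into $|\partial_\varepsilon u^\varepsilon(0)|\le C$.

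## 2. Notation and standard facts

Unless stated otherwise, $C$ has the dependence stated in Theorem 1. Put $d(x)=\operatorname{dist}(x,\partial\Omega)$. For a polynomial, $\|P\|$ is the sum of the absolute values of its coefficients. We write $v\in\mathcal P(\kappa)$ if
$$\mathcal M^-(D^2v)\le\kappa\quad\text{and}\quad\mathcal M^+(D^2v)\ge-\kappa,$$
where $\mathcal M^\pm$ are the Pucci operators with constants $\lambda,\Lambda$.

**(A) Krylov–Safonov theory** [CC; GT, Ch. 9]. We use the Alexandrov–Bakelman–Pucci (ABP) estimate, the strong maximum principle, the Hölder estimates, and the weak Harnack inequality, whose exponent we denote by $p_0>0$. In particular $\|u^\varepsilon\|_{C^{\alpha_0}(\bar\Omega)}\le C$, with $\alpha_0>0$ and $C$ independent of $\varepsilon,K_0,\gamma$.

**(B) Convex equations** [Sa; see also CC, SS]. There is $\bar\alpha=\bar\alpha(n,\lambda,\Lambda)\in(0,1)$ with the following property. Let $G(M,p,t,x)$ be uniformly elliptic, convex in $M$, Lipschitz in $(p,t)$ and nonincreasing in $t$. Suppose that $G(0,0,0,\cdot)$ is bounded and that
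$$[G(M,p,t,\cdot)]_{C^\beta}\le C(1+|M|+|p|+|t|),\qquad 0<\beta\le\min(\alpha,\bar\alpha).$$
Then the Dirichlet problem with $C^{2,\alpha}$ domain and data has a unique solution in $C^{2,\beta}(\bar\Omega)$. Local $C^{2,\beta}$ estimates hold in the interior and up to a portion of the boundary. They depend on the structure constants, the supremum of the solution, and the $C^{2,\alpha}$ norms of that portion and of the data on it.

In particular, let $G=G(M)$ with $G(0)=0$. Let $|v|\le1$ be a viscosity solution in $B_{3/4}$, or in $B_{3/4}\cap\{x_n>0\}$ with $v=0$ on $\{x_n=0\}$. Then the second-order Taylor polynomial $P$ of $v$ at $0$ satisfies

$$\|P\|\le C_0,\qquad G(D^2P)=0,\qquad |v-P|\le C_0|x|^{2+\bar\alpha}, \tag{2.1}$$

with $C_0=C_0(n,\lambda,\Lambda)$.

Decreasing $\alpha$, we assume from now on that $\alpha<\min(\alpha_0,\bar\alpha)$.

**(C) Cell problems** [E1; KL2, §2]. Let $\mathcal C$ be the class of operators $H(M,y)$ that are convex in $M$, elliptic with constants $\lambda,\Lambda$, periodic with respect to a rotated copy of $\mathbb Z^n$, and satisfy (F4) with *some* constant and exponent.

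For $H\in\mathcal C$ and each $M$, there is a unique number $\bar H(M)$ for which
$$H(M+D^2w,y)=\bar H(M)$$
has a periodic solution $w$, called the corrector. It lies in $C^{2,\beta}$ for some $\beta>0$. With the normalization $w(0)=0$,

$$|\bar H(M)|+\|w\|_\infty\le C(n,\lambda,\Lambda)\big(|M|+\|H(0,\cdot)\|_\infty\big). \tag{2.2}$$

The operator $\bar H$ is convex and has the same ellipticity constants. For $A>0$, the recentered operator $A^{-1}H(AN+M+D^2w(y),y)$, as a function of $(N,y)$, again belongs to $\mathcal C$.

Freezing $(p,t,x)$ defines $\bar F$, which inherits (F1) and (F2) by the maximum principle. Thus (B) applies to both (1.1) and (1.2). The perturbed test function method [E1] gives $u^\varepsilon\to\bar u$ uniformly.

## 3. A uniform $C^{1,1}$ estimate up to the boundary

Call $(D,\Gamma)$ *$\sigma$-flat* if either $(D,\Gamma)=(B_1,\emptyset)$, or
$$D=B_1\cap\{x_n>\varphi(x')\},\qquad\Gamma=B_1\cap\{x_n=\varphi(x')\},$$
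where $\varphi(0)=0$, $D\varphi(0)=0$ and $\|D^2\varphi\|_{C^\alpha(|x'|\le1)}\le\sigma$. In the next two lemmas $v\in C^2(D)\cap C(\bar D)$, and constants depend only on $n,\lambda,\Lambda,\alpha$.

**Lemma 3.1.** *There are $\mu,\delta\in(0,\frac12)$ and $C_1$ with the following property. Let $H\in\mathcal C$ with $H(0,\cdot)=0$, let $\varepsilon,\sigma\le\delta$, and let $(D,\Gamma)$ be $\sigma$-flat. Suppose that*
$$|v|\le1\ \text{ and }\ |H(D^2v,x/\varepsilon)|\le\delta\ \text{ in }D,\qquad |v|\le\delta\ \text{ on }\Gamma .$$
*Then there is a quadratic polynomial $P$ with $\bar H(D^2P)=0$ such that, if $w$ is the corrector at $D^2P$,*
$$\|P\|+\|w\|_\infty\le C_1,\qquad |P|\le C_1\sigma|x|^{2+\alpha}\ \text{ on }\Gamma,$$
$$|v-P-\varepsilon^2w(\cdot/\varepsilon)|\le\mu^{2+\alpha}\ \text{ in }D\cap B_\mu .$$

*Proof.* Choose $\mu\le1/4$ with $C_0\mu^{\bar\alpha}\le\mu^\alpha/2$. Suppose the conclusion fails for $\delta=1/j$, with data $H_j,\varepsilon_j,\sigma_j,D_j,v_j$. The constant $C_1$ is fixed below, independently of this sequence.

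Pass to a subsequence along which all the $D_j$ are of the same type, $\bar H_j\to G$ locally uniformly, and $v_j\to v$ locally uniformly in the limiting ball or half ball. In the second case, exterior-sphere barriers give
$$|v_j|\le 1/j+C\operatorname{dist}(\cdot,\Gamma_j)\quad\text{in }D_j\cap B_{3/4},$$
so $v$ vanishes continuously on the flat boundary.

We claim that $G(D^2v)=0$. Let a quadratic $\phi$ touch $v$ strictly from above at an interior point, and let $w_j$ be the corrector of $H_j$ at $D^2\phi$. By (2.2), $v_j-\phi-\varepsilon_j^2w_j(\cdot/\varepsilon_j)$ has a nearby local maximum for large $j$. Ellipticity at that maximum gives $\bar H_j(D^2\phi)\ge-1/j$. Hence $G(D^2\phi)\ge0$. The other inequality is symmetric.

Let $P$ be given by (2.1). In the ball case put $P_j=P+t_jx_n^2$. In the half-ball case $P=x_n(a_0+a_1\cdot x)$, and we put
$$P_j=P-\tfrac12a_0\,D^2\varphi_j(0)x'\cdot x'+t_jx_n^2 .$$
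By ellipticity we can choose $t_j\to0$ so that $\bar H_j(D^2P_j)=0$.

Taylor's formula for $\varphi_j$ gives $|P_j|\le C\sigma_j|x|^{2+\alpha}$ on $\Gamma_j$. The correctors at $D^2P_j$ are bounded by (2.2). These bounds determine $C_1$. Finally,
$$\limsup_j\ \sup_{D_j\cap B_\mu}|v_j-P_j|\le C_0\mu^{2+\bar\alpha}\le\tfrac12\mu^{2+\alpha}.$$
So the conclusion holds for large $j$, a contradiction. ∎

**Lemma 3.2.** *There is $\delta_1>0$ with the following property. Let $H\in\mathcal C$ with $|H(0,\cdot)|\le J$, and let $(D,\Gamma)$ be $\delta_1$-flat. Suppose that*
$$|v|\le J\ \text{ and }\ |H(D^2v,x/\varepsilon)|\le J|x|^\alpha\ \text{ in }D,\qquad |v-P|\le J|x|^{2+\alpha}\ \text{ on }\Gamma,$$
*where $P$ is quadratic and $\|P\|\le J$. Then there is an affine $\ell$ with $\|\ell\|\le CJ$ and $|v-\ell|\le CJ(\varepsilon+|x|)^2$ in $D$.*

*Proof.* Put $S=(1-\mu^\alpha)^{-1}+(1-\mu^2)^{-1}$ and $\delta_1=\delta/(1+C_1S)$. If $\varepsilon>\delta_1$, take $\ell=0$. Assume $\varepsilon\le\delta_1$.

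Add to $P$ a term $tx_n^2$, with $|t|\le CJ$, so that $\bar H(D^2P)=0$. Let $w$ be the corrector. With $A=CJ/\delta_1$, replace $v$ by $(v-P-\varepsilon^2w(\cdot/\varepsilon))/A$ and $H$ by the recentered operator. This reduces us to the case
$$H(0,\cdot)=0,\quad |v|\le1,\quad |H(D^2v,x/\varepsilon)|\le\delta_1|x|^\alpha,\qquad |v|\le\delta_1(|x|^{2+\alpha}+\varepsilon^2)\ \text{ on }\Gamma .$$

Let $r_k=\mu^k$, let $N$ be the first index with $r_N<\varepsilon/\delta_1$, and set
$$\omega_k=r_k^\alpha+\Big(\frac{\varepsilon}{\delta_1r_k}\Big)^2 .$$
Then $\sum_{k<N}\omega_k\le S$, $\omega_N\le C$ and $\omega_{k+1}\ge\mu^\alpha\omega_k$. The second term in $\omega_k$ will absorb the boundary values of the correctors, so no boundary layer corrector is needed.

For $k\le N$ we construct
$$P_k=\sum_{j<k}\omega_jr_j^2\,\tilde P_j(\cdot/r_j),\qquad w_k=\sum_{j<k}\omega_j\tilde w_j,$$
where $(\tilde P_j,\tilde w_j)$ is produced by Lemma 3.1 with $\sigma=\delta_1r_j$, such that

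$$H(D^2P_k+D^2w_k,y)=0,\qquad |v-P_k-\varepsilon^2w_k(\cdot/\varepsilon)|\le\omega_kr_k^2\ \text{ in }D\cap B_{r_k}. \tag{3.1}$$

This holds for $k=0$. Assume it holds for some $k<N$, and define
$$v_k(x)=\frac{(v-P_k-\varepsilon^2w_k(\cdot/\varepsilon))(r_kx)}{\omega_kr_k^2},\qquad H_k(M,y)=\frac{H(\omega_kM+D^2P_k+D^2w_k(y),y)}{\omega_k}.$$
Then $H_k\in\mathcal C$ and $H_k(0,\cdot)=0$. The rescaled domain is $\delta_1r_k$-flat, and the rescaled period is $\varepsilon/r_k\le\delta$. Also $|v_k|\le1$ and
$$|H_k(D^2v_k,r_kx/\varepsilon)|\le\delta_1r_k^\alpha/\omega_k\le\delta .$$

On $\Gamma\cap B_{r_k}$ we have
$$|P_k|\le C_1\delta_1\sum_{j<k}\omega_jr_j^{1-\alpha}|x|^{2+\alpha}\le C_1S\delta_1|x|^{2+\alpha}.$$
Since $\|w_k\|_\infty\le C_1S$, on the same set
$$|v-P_k-\varepsilon^2w_k(\cdot/\varepsilon)|\le(1+C_1S)(\delta_1r_k^{2+\alpha}+\varepsilon^2)\le\delta\omega_kr_k^2 .$$
Thus Lemma 3.1 applies to $v_k$ and gives (3.1) for $k+1$.

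Let $\ell$ be the affine part of $P_N$. We have $\|P_N\|\le C$, and $|P_N-P_k|\le Cr_k^2$ on $B_{r_k}$. So (3.1) gives $|v-\ell|\le C(r_k^2+\varepsilon^2)$ in $D\cap B_{r_k}$ for every $k\le N$. Since $r_N\le C\varepsilon$, the lemma follows. ∎

**Proposition 3.3.** *Let $0<\varepsilon\le1$ and $u=u^\varepsilon$. For each $z\in\bar\Omega$ there is an affine $\ell_z$ with $|D\ell_z|\le C$ and*

$$|u(x)-\ell_z(x)|\le C(\varepsilon+|x-z|)^2\qquad(x\in\bar\Omega). \tag{3.2}$$

*For $z\in\partial\Omega$,*

$$|Du(z)-D\ell_z|\le C\varepsilon. \tag{3.3}$$

*If $C$ is allowed to depend on $K_0$ and $\gamma$, then (3.3) holds for all $z\in\bar\Omega$, and $\|u\|_{C^2(\bar\Omega)}\le C$.*

*Proof.* If $F$ is independent of $p$, put $J=1+\|u\|_{C^\alpha}$, which is bounded by (A). Otherwise put $J=1+\|u\|_{C^{1,\alpha}}$. We first prove all the estimates with $CJ$ in place of $C$.

The operator $H_z(M,y)=F(M,Du(z),u(z),z,y)$ belongs to $\mathcal C$. By (F2),
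$$|H_z(0,\cdot)|\le CJ,\qquad |H_z(D^2u(x),x/\varepsilon)|\le CJ|x-z|^\alpha .$$

If $z\in\partial\Omega$, a rigid motion and a fixed dilation make the domain $\delta_1$-flat at $z$. Lemma 3.2, with $P$ the Taylor polynomial of $g$, gives (3.2) in a fixed neighborhood of $z$, and hence in $\bar\Omega$.

If $z\in\Omega$, let $z'$ be a nearest boundary point and $d=d(z)$. If $d\le\varepsilon$, take $\ell_z=\ell_{z'}$. Otherwise apply Lemma 3.2 in $B_1$ to $d^{-2}(u-\ell_{z'})(z+dx)$, which is bounded by $CJ$. This gives an $\ell_z$ satisfying (3.2) in $B_d(z)$, with
$$|\ell_z-\ell_{z'}|\le CJd(d+|x-z|).$$
Outside $B_d(z)$, (3.2) now follows from the estimate at $z'$.

Next consider $\tilde u(x)=(J\varepsilon^2)^{-1}(u-\ell_z)(z+\varepsilon x)$ for $|x|<4$. It is bounded and belongs to $\mathcal P(C)$. In a graph parametrization of the rescaled boundary, its boundary values have second derivatives bounded in $C^\alpha$, because $|D\ell_z|\le CJ$. Being bounded, these boundary values are locally bounded in $C^{2,\alpha}$. For $z\in\partial\Omega$, barriers therefore give $|D\tilde u(0)|\le C$, which is (3.3).

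Finally, regard $Du$ and $u$ in (1.1) as given functions of $x$. Then $\tilde u$ solves a convex equation $G(D^2\tilde u,x)=0$ with
$$|G(0,\cdot)|\le C,\qquad [G(M,\cdot)]_{C^{\min(\alpha,\gamma)}}\le C(1+|M|),$$
where $C$ may now depend on $K_0$ and $\gamma$. By (B), $|D\tilde u(0)|+|D^2\tilde u(0)|\le C$. This gives (3.3) everywhere and $\|u\|_{C^2}\le CJ$. The interpolation inequality $\|u\|_{C^{1,\alpha}}\le\theta\|u\|_{C^2}+C_\theta\|u\|_\infty$ then gives $J\le C$. ∎

## 4. The Green measure of the linearized operator

Until the end of the proof of Proposition 7.1, assume that **$F$ is smooth and $0\in\Omega$**. No constant will depend on this smoothness or on the position of the origin in $\Omega$.

Write $u=u^\varepsilon$. By (B) and Schauder theory, $u\in C^{2,\beta}(\bar\Omega)\cap C^\infty(\Omega)$. Define
$$\mathcal L=a:D^2+b\cdot D+c,\qquad(a,b,c)=(F_M,F_p,F_t).$$
Here and below, derivatives of $F$ are evaluated at $(D^2u,Du,u,x,x/\varepsilon)$, and $F_x$ is the gradient in the slow variable. We have
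$$\lambda I\le a\le\Lambda I,\qquad |b|\le K,\qquad -K\le c\le0,\qquad |F_x|\le C.$$

For $h\in L^\infty(\Omega)$, let $\psi$ be the strong solution of $\mathcal L\psi=-h$ with zero boundary values. The functional $h\mapsto\psi(0)$ is positive, and by ABP it is bounded in the $L^n$ norm. Hence $\psi(0)=\int h\,dm$ for an absolutely continuous measure $m\ge0$ with $m(\Omega)\le C$.

By the maximum principle, if $\phi\in C^2(\Omega)\cap C(\bar\Omega)$ and $\mathcal L\phi$ is bounded, then

$$\Big|\phi(0)+\int\mathcal L\phi\,dm\Big|\le\max_{\partial\Omega}|\phi|. \tag{4.1}$$

In particular,

$$\int\mathcal L\phi\,dm\le0\qquad\text{if }\phi\ge0\text{ and }\phi|_{\partial\Omega}=0. \tag{4.2}$$

Part (b) of the next lemma is the doubling property of [FS].

**Lemma 4.1.**

*(a) $m(\{d<r\})\le Cr^2$ for all $r>0$.*

*(b) If $B_r(z)\subset\Omega$, $r\le1$ and $0<\theta<\frac12$, then $m(B_{r/2}(z))\le C_\theta\, m(B_{\theta r}(z))$.*

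*(c) If $\eta\in C_c^\infty(\Omega)$, $0\le\eta\le1$, and $v$ is smooth near $\operatorname{supp}\eta$, then*
$$\int\eta^2\big(\lambda|Dv|^2+2v\mathcal Lv\big)\,dm\le C\int v^2\big(|D\eta|+|D\eta|^2+|D^2\eta|\big)\,dm .$$

*Proof.* (a) It suffices to treat small $r$. Let $\chi(s)=8-(2-s)_+^3$, so that $0\le\chi'\le-\chi''$ for $s\ge0$. For $\phi=r^2\chi(d/r)$,
$$\mathcal L\phi\le\lambda\chi''+Cr\chi'\le\tfrac\lambda2\chi''\le-3\lambda\mathbf 1_{\{d<r\}} .$$
By (4.1), $3\lambda\, m(\{d<r\})\le\phi(0)\le8r^2$.

(b) Let $\Psi=\varrho^N$, where $\varrho=(1-|x-z|^2/r^2)_+$ and $N\ge3$. Then
$$\mathcal L\Psi\ge r^{-2}\varrho^{N-2}\big(4\lambda N(N-1)|x-z|^2r^{-2}-CN\big).$$
For $N$ large depending on $\theta$, this gives

$$\mathcal L\Psi\ge c_\theta r^{-2}\mathbf 1_{B_{r/2}(z)\setminus B_{\theta r}(z)}-C_\theta r^{-2}\mathbf 1_{B_{\theta r}(z)},\qquad c_\theta>0. \tag{4.3}$$

Apply (4.2).

(c) We have
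$$\mathcal L(\eta^2v^2)=\eta^2\big(2v\mathcal Lv+2aDv\cdot Dv-cv^2\big)+8\eta v\,aD\eta\cdot Dv+v^2(a:D^2+b\cdot D)\eta^2 .$$
Use $c\le0$, Young's inequality and (4.2). ∎

We also need a Poincaré-type inequality. For a ball $B$, put
$$[s]_B=\inf_{\kappa\in\mathbb R}\Big(\frac1{|B|}\int_B|s-\kappa|^{p_0}dx\Big)^{1/p_0}.$$

**Lemma 4.2.** *Let $B_{12r}(z)\subset\Omega$ with $r\le1/12$, and let $s$ be smooth near $\bar B_{2r}(z)$. Then*
$$m(B_r(z))\,[s]_{B_r(z)}\le Cr\int_{B_{2r}(z)}\big(1+|s|+|Ds|^2+|\mathcal Ls|\big)\,dm .$$

*Proof.* Balls are centered at $z$ unless indicated. Put
$$h=|\mathcal Ls|+K|s|+\Lambda r^{-1}|Ds|^2 .$$
Let $\psi\ge0$ be the classical solution of $\mathcal L\psi=-h$ in $B_{2r}$ with $\psi=0$ on $\partial B_{2r}$. Let $\psi_0=\psi(x_1)$ be its minimum over $\bar B_r$.

The function $\Phi(t)=\sqrt{r^2+t^2}$ satisfies $|\Phi'|\le1$ and $0\le\Phi''\le1/r$. Hence $\mathcal L[\Phi(s-s(x_1))]\le h$. So $\Phi(s-s(x_1))+\psi$ is a nonnegative supersolution in $B_{2r}$, with value $r+\psi_0$ at $x_1$. The weak Harnack inequality gives
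$$[s]_{B_r}\le C(r+\psi_0).$$
It remains to show that

$$\psi_0\,m(B_r)\le Cr^2\int_{B_{2r}}h\,dm. \tag{4.4}$$

We may assume $\psi_0>0$. Let $\Psi$ be the function in (4.3) for the radius $8r$ and $\theta=1/8$. Choose a convex $\chi\in C^2(\mathbb R)$ with $\chi=0$ on $(-\infty,0]$ and $\chi'=1$ on $[\psi_0/2,\infty)$. Define
$$\phi=\tfrac12\psi_0\Psi+\chi\big(\psi-\tfrac12\psi_0\Psi\big).$$
The second term vanishes near $\partial B_{2r}$, and we extend it by zero. Then $\phi\in C_c^2(\Omega)$ and $\phi\ge0$.

Since $\chi''\ge0$, $c\le0$ and $\chi(t)\le t\chi'(t)$,
$$\mathcal L\phi\ge\tfrac12\psi_0(1-\chi')\mathcal L\Psi-\chi'h\qquad\text{in }B_{2r}.$$
On $B_r$ we have $\chi'=1$, and outside $B_r$ we have $\mathcal L\Psi\ge0$. Therefore, for some $c_0>0$,
$$\mathcal L\phi\ge c_0\psi_0r^{-2}\mathbf 1_{B_{4r}\setminus B_{2r}}-h\mathbf 1_{B_{2r}}\qquad\text{in }\Omega .$$
By (4.2), $\psi_0\,m(B_{4r}\setminus B_{2r})\le Cr^2\int_{B_{2r}}h\,dm$.

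The annulus contains a ball $B_r(z')$ with $|z'-z|=3r$. By Lemma 4.1(b), $m(B_r)\le m(B_{4r}(z'))\le Cm(B_r(z'))$. This proves (4.4). ∎

## 5. A rigidity lemma for lattice differences

Fix $R=4n$ and $\mathcal E=\{e_i\}\cup\{e_i+e_l:i<l\}$. In this section only, write
$$\tau_iw=w(\cdot+e_i),\qquad\nabla_i=\tau_i-1,\qquad\Delta_kw=w(\cdot+k)+w(\cdot-k)-2w .$$

**Lemma 5.1.** *For each $\theta>0$ there is $C_\theta=C(\theta,n,\lambda,\Lambda)$ with the following property. Let $w\in C^2(B_{3R})$, and suppose that $\nabla_iw\in\mathcal P(\kappa)$ in $B_{2R}$ for every $i$. Put*
$$E(r)=\sum_i\ \inf_{\ell\text{ affine}}\|\nabla_iw-\ell\|_{L^\infty(B_r)} .$$
*Then*
$$E(R)\le\theta E(2R)+C_\theta\Big(\kappa+\sum_{k\in\mathcal E}[\Delta_kw]_{B_{2R}}\Big).$$

*Proof.* Otherwise, after normalization, there are functions $w_j$ with
$$E_j(2R)=1,\qquad E_j(R)>\theta,\qquad\kappa_j+\sum_k[\Delta_kw_j]_{B_{2R}}\to0 .$$
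Subtract from $\nabla_iw_j$ a best affine approximation on $B_{2R}$. By the Hölder estimates, a subsequence of the resulting functions converges locally uniformly in $B_{2R}$ to some $h_i\in\mathcal P(0)$.

We have the operator identities
$$\nabla_i^2=\tau_i\Delta_{e_i},\qquad 2\nabla_i\nabla_l=\tau_i\Delta_{e_i+e_l}-\tau_i\tau_l\Delta_{e_i}-\Delta_{e_l}\quad(i\ne l).$$
They show that $\nabla_l\nabla_iw_j$, minus a suitable constant, tends to zero in measure on $B_{2R-2}$. Hence each $\nabla_lh_i$ is constant on that ball.

After subtracting a linear function from $h_i$, we have $\nabla_lh_i=0$ on $B_{2R-2}$ for all $l$. Any point of this ball can be moved into $[-\frac12,\frac12]^n$ by unit coordinate steps that decrease its norm. So $h_i$ attains its maximum over $B_{2R-2}$ in that cube. By the strong maximum principle, $h_i$ is constant on $B_{2R-2}$. It follows that $E_j(R)\to0$, a contradiction. ∎

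## 6. Weighted estimates for lattice differences

Let $\varepsilon\le\varepsilon_0$, where $\varepsilon_0$ is small depending on $n$ and $\Omega$. Put $\Omega_j=\{x\in\Omega:d(x)>jR\varepsilon\}$. By Lemma 4.1(a), for each fixed $j$,

$$m(\Omega\setminus\Omega_j)\le C_j\varepsilon^2. \tag{6.1}$$

On $\Omega_1$ define
$$v_i=\frac{u(\cdot+\varepsilon e_i)-u}{\varepsilon},\qquad s_k=\frac{u(\cdot+\varepsilon k)+u(\cdot-\varepsilon k)-2u}{\varepsilon^2},$$
$$\Theta=1+\sum_{k\in\mathcal E}\big(|Ds_k|^2+|\mathcal Ls_k|\big).$$
By (3.2), $|v_i|+|s_k|\le C$.

**Lemma 6.1.** *In $\Omega_1$ we have $v_i\in\mathcal P(C)$ and*

$$|\mathcal Lv_i+F_{x_i}|\le C\varepsilon\Theta. \tag{6.2}$$

*Moreover,*

$$\int_{\Omega_2}\Theta\,dm\le C. \tag{6.3}$$

*Proof.* Let $q(x)=(Du(x),u(x),x)$. If $F$ is independent of $p$, use $q(x)=(0,u(x),x)$ instead. In both cases Proposition 3.3 bounds the first two components of $q$ and gives
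$$|q(x+\varepsilon k)-q(x)|\le C\varepsilon\qquad(x\in\Omega_1,\ \pm k\in\mathcal E).$$
By periodicity,
$$F\big(D^2u(x+\varepsilon k),q(x+\varepsilon k),x/\varepsilon\big)=0=F\big(D^2u(x),q(x),x/\varepsilon\big).$$
Together with (F1) and (F2), this gives $v_i\in\mathcal P(C)$.

The tangent-plane inequality from (F3), applied to the same identity, gives
$$X_k:=\mathcal L\big(u(\cdot+\varepsilon k)-u\big)+\varepsilon k\cdot F_x\le C\varepsilon^2\qquad(\pm k\in\mathcal E).$$
Since $X_k+X_{-k}=\varepsilon^2\mathcal Ls_k$, we obtain
$$\mathcal Ls_k\le C,\qquad |X_k|\le C\varepsilon^2(1+|\mathcal Ls_k|).$$
For $k=e_i$, the second inequality gives (6.2).

Let $\sigma=1+\|s_k\|_{L^\infty(\Omega_1)}-s_k$. Then $1\le\sigma\le C$ and $\mathcal L\sigma\ge-C$. Considering the two signs of $\mathcal L\sigma$ separately, we get
$$\sigma\mathcal L\sigma\ge|\mathcal Ls_k|-C .$$
Choose a cutoff $\eta\in C_c^\infty(\Omega_1)$ with $\eta=1$ on $\Omega_2$ and $|D^j\eta|\le C\varepsilon^{-j}$ for $j=1,2$. Lemma 4.1(c), applied to $\sigma$, and (6.1) give
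$$\int_{\Omega_2}\big(|Ds_k|^2+|\mathcal Ls_k|\big)\,dm\le Cm(\Omega)+C\varepsilon^{-2}m(\Omega\setminus\Omega_2)\le C.\qquad∎$$

Let $Z=\varepsilon\mathbb Z^n\cap\Omega_{24}$ and $Z'=\varepsilon\mathbb Z^n\cap\Omega_{21}$. For $z\in Z'$ put
$$Q_z=z+\varepsilon[-\tfrac12,\tfrac12)^n,\qquad m_z=m(Q_z),\qquad E_z=\sum_i\inf_{\ell\text{ affine}}\|v_i-\ell\|_{L^\infty(B_{R\varepsilon}(z))}.$$
By (3.2), $|v_i-\partial_i\ell_z|\le C\varepsilon$ on $B_{R\varepsilon}(z)$. With Lemma 4.1(b), this gives

$$E_z\le C\varepsilon,\qquad m(B_{4R\varepsilon}(z))\le Cm_z. \tag{6.4}$$

The next lemma shows that, on average with respect to $m$, the quantity $E_z$ is smaller by a further factor of $\varepsilon$.

**Lemma 6.2.** $\displaystyle\sum_{z\in Z}m_zE_z\le C\varepsilon^2$.

*Proof.* For $z\in Z$, define $E_z^*$ like $E_z$ but on $B_{2R\varepsilon}(z)$. Apply Lemma 5.1 to $w(y)=\varepsilon^{-2}u(z+\varepsilon y)$. Here
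$$\nabla_iw(y)=\varepsilon^{-1}v_i(z+\varepsilon y)\in\mathcal P(C\varepsilon),\qquad\Delta_kw(y)=s_k(z+\varepsilon y).$$
We obtain
$$E_z\le\theta E_z^*+C_\theta\varepsilon\Big(\varepsilon+\sum_k[s_k]_{B_{2R\varepsilon}(z)}\Big).$$
Multiply by $m_z$ and use Lemma 4.2 with $r=2R\varepsilon$:

$$m_zE_z\le\theta m_zE_z^*+C_\theta\varepsilon^2\int_{B_{4R\varepsilon}(z)}\Theta\,dm. \tag{6.5}$$

Consider the lattice points $z'$ with $|z'-z|\le3R\varepsilon$. They belong to $Z'$, they are connected by nearest-neighbor steps, and the balls $B_{R\varepsilon}(z')$ cover $B_{2R\varepsilon}(z)$. For neighbors $z',z''$, the intersection of the two balls contains a ball of radius $\varepsilon$. So the two best affine approximations of $v_i$ differ by at most $C(E_{z'}+E_{z''})$ on $B_{2R\varepsilon}(z)$.

Chaining these bounds gives $E_z^*\le C\sum_{z'}E_{z'}$. Also $m_z\le Cm_{z'}$ by (6.4). Now sum (6.5) over $z\in Z$, using (6.3) and the bounded overlap of the balls:
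$$\sum_Zm_zE_z\le C_*\theta\sum_{Z'}m_zE_z+C_\theta\varepsilon^2,$$
where $C_*$ is independent of $\theta$. By (6.1) and (6.4), the terms in $Z'\setminus Z$ contribute at most $C\varepsilon^3$. Choose $\theta=1/(2C_*)$ and absorb. ∎

### A smooth approximation of $u$

For $x\notin\bar\Omega$ near $\partial\Omega$, with nearest boundary point $x^*$, extend $u$ by
$$u(x)=u(x^*)+Du(x^*)\cdot(x-x^*).$$
Then, for every $z\in\bar\Omega$,

$$|u-\ell_z|\le C\varepsilon^2\quad\text{on }B_{n\varepsilon}(z). \tag{6.6}$$

To see this at an exterior point $x\in B_{n\varepsilon}(z)$, note that (3.2) and (3.3) give $|u(x)-\ell_{x^*}(x)|\le C\varepsilon^2$. Also $|\ell_{x^*}-\ell_z|\le C\varepsilon^2$ on $\Omega\cap B_\varepsilon(x^*)$, which contains a ball of radius $\varepsilon/2$. Since the difference is affine, a bound of the same form holds at $x$.

Let $\rho_0$ be a smooth even probability density supported in $B_{1/2}$. Put
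$$\rho=\rho_0*\mathbf 1_{[-1/2,1/2]^n},\qquad\rho_\varepsilon=\varepsilon^{-n}\rho(\cdot/\varepsilon),\qquad U=\rho_\varepsilon*u .$$
Convolution with $\rho_\varepsilon$ preserves affine functions. Hence (6.6) gives $|DU(z)-D\ell_z|\le C\varepsilon$, and on $\bar\Omega$

$$|U-u|\le C\varepsilon^2,\qquad |DU|+|D^2U|+\varepsilon|D^3U|\le C. \tag{6.7}$$

By Proposition 3.3,

$$|DU-Du|\le C\varepsilon\quad\text{on }\partial\Omega,\text{ and on all of }\bar\Omega\text{ if }F\text{ depends on }p. \tag{6.8}$$

Let $\rho^i$ be the convolution of $\rho_0$ with the surface measure on the face $\{x_i=\frac12\}$ of the unit cube. It is a smooth probability density supported in $[-1,1]^n$, and $\partial_i\rho=\rho^i(\cdot+e_i)-\rho^i$. Therefore

$$\partial_iU=\rho^i_\varepsilon*v_i\quad\text{in }\Omega_2. \tag{6.9}$$

Define a vector field $\xi$ on $\Omega_1$ by $\xi_i=v_i-\partial_iU$. Both $v_i(z)$ and $\partial_iU(z)$ are within $C\varepsilon$ of $\partial_i\ell_z$, so $|\xi|\le C\varepsilon$.

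**Lemma 6.3.**
$$\int_{\Omega_{25}}|D\xi|\,dm\le C\varepsilon,\qquad\int_{\Omega_{25}\setminus\Omega_{26}}|D\xi|\,dm\le C\varepsilon^2 .$$

*Proof.* Fix $z\in Z$ and $i$. Let $\ell$ be a best affine approximation of $v_i$ on $B=B_{R\varepsilon}(z)$. Since $|\ell-\partial_i\ell_z|\le C\varepsilon$ on $B$, we have $|\ell|+|D\ell|\le C$ there. By (6.2), the function $h=v_i-\ell$ satisfies
$$|h|\le E_z,\qquad|\mathcal Lh|\le C(1+\varepsilon\Theta)\qquad\text{in }B.$$

Apply Lemma 4.1(c) with a cutoff supported in $B$ and equal to $1$ on $Q_z$. Using (6.4),
$$\int_{Q_z}|Dh|^2dm\le C\varepsilon^{-2}E_z^2m_z+CE_z\int_B(1+\varepsilon\Theta)\,dm .$$
The Cauchy–Schwarz and Young inequalities then give
$$\int_{Q_z}|Dh|\,dm\le C\varepsilon^{-1}E_zm_z+C\varepsilon\int_B(1+\varepsilon\Theta)\,dm .$$

By (6.9), $D\xi_i=Dh-(D\rho^i_\varepsilon)*h$ on $Q_z$. The last term is bounded by $CE_z/\varepsilon$. Thus
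$$\int_{Q_z}|D\xi|\,dm\le C(\varepsilon^{-1}E_z+\varepsilon)m_z+C\varepsilon^2\int_B\Theta\,dm .$$

The cubes $Q_z$, $z\in Z$, cover $\Omega_{25}$. Summing over them and using Lemma 6.2 and (6.3) proves the first estimate. For the second, sum only over $z\in Z\setminus\Omega_{27}$, and use $E_z\le C\varepsilon$, (6.1) and (6.3). ∎

## 7. Differentiation in $\varepsilon$ and proof of the results

**Proposition 7.1.** *If $F$ is smooth and $0\in\Omega$, then $\varepsilon\mapsto u^\varepsilon(0)$ is continuously differentiable, and*
$$|\partial_\varepsilon u^\varepsilon(0)|\le C\qquad(0<\varepsilon\le\varepsilon_0).$$

*Proof.* Since $c\le0$, the Dirichlet problem for $\mathcal L$ is uniquely solvable in $C^{2,\beta}(\bar\Omega)$. By the implicit function theorem and uniqueness for (1.1), the map $\varepsilon\mapsto u^\varepsilon$ is $C^1$ with values in that space.

*The scaling identity.* The operator $\mathcal T=\varepsilon\partial_\varepsilon+x\cdot D$ annihilates $x/\varepsilon$. Put
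$$V=\mathcal Tu-2u=\varepsilon\partial_\varepsilon u+x\cdot Du-2u .$$
Then $\mathcal TD^2u=D^2V$, $\mathcal TDu=DV+Du$ and $\mathcal Tu=V+2u$. Applying $\mathcal T$ to (1.1) gives

$$\mathcal LV=-x\cdot F_x-b\cdot Du-2cu. \tag{7.1}$$

No derivative of $F$ in the fast variable appears.

*An approximate solution of (7.1).* Choose a cutoff $\zeta\in C_c^\infty(\Omega_{25})$ with $\zeta=1$ on $\Omega_{26}$ and $|D^j\zeta|\le C\varepsilon^{-j}$ for $j=1,2$. Define
$$Y=DU+\zeta\xi,\qquad W=x\cdot Y-2U .$$
We have $\mathcal L(x\cdot Y)=x\cdot\mathcal LY+2a:DY+b\cdot Y$. Combining this with (7.1),

$$\mathcal L(W-V)=x\cdot(\mathcal LY+F_x)+2a:D(\zeta\xi)+b\cdot(\zeta\xi+Du-DU)+2c(u-U). \tag{7.2}$$

We estimate the four terms in $L^1(m)$.

The last two terms are bounded pointwise by $C\varepsilon$. This follows from (6.7), (6.8) and $|\xi|\le C\varepsilon$, since $b=0$ when $F$ is independent of $p$.

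The second term has $L^1(m)$ norm at most $C\varepsilon$, by Lemma 6.3 and (6.1).

For the first term, we have $|x|\le\operatorname{diam}\Omega$ and
$$\begin{aligned}\mathcal LY_i+F_{x_i}={}&\zeta(\mathcal Lv_i+F_{x_i})+(1-\zeta)(\mathcal L\partial_iU+F_{x_i})\\&+2aD\zeta\cdot D\xi_i+\xi_i(a:D^2\zeta+b\cdot D\zeta).\end{aligned}$$
By (6.2) and (6.7), the absolute value of this expression is at most
$$C\varepsilon\Theta\,\mathbf 1_{\Omega_{25}}+C\varepsilon^{-1}\mathbf 1_{\Omega\setminus\Omega_{26}}+C\varepsilon^{-1}|D\xi|\,\mathbf 1_{\Omega_{25}\setminus\Omega_{26}} .$$
Each summand has integral at most $C\varepsilon$, by (6.3), (6.1) and Lemma 6.3 respectively. Hence
$$\int_\Omega|\mathcal L(W-V)|\,dm\le C\varepsilon .$$

*Conclusion.* On $\partial\Omega$ we have $\partial_\varepsilon u=0$ and $\zeta=0$. So (6.7) and (6.8) give
$$|W-V|=|x\cdot(DU-Du)-2(U-u)|\le C\varepsilon\qquad\text{on }\partial\Omega .$$
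The function $W-V$ lies in $C^2(\Omega)\cap C(\bar\Omega)$, and for fixed $\varepsilon$ the right side of (7.2) is bounded. Thus (4.1) yields $|(W-V)(0)|\le C\varepsilon$. At the origin the gradient terms vanish, and
$$(W-V)(0)=-\varepsilon\partial_\varepsilon u(0)+2(u-U)(0).$$
Since $|u-U|\le C\varepsilon^2$, the proposition follows. ∎

**Proof of Theorem 1.** Both $u^\varepsilon$ and $\bar u$ are bounded by $C$, so we may assume $\varepsilon\le\varepsilon_0$.

First let $F$ be smooth. Fix $x_0\in\Omega$ and $\varepsilon$. For $0<\tau\le\varepsilon$, let $\hat u^\tau$ solve
$$F\Big(D^2\hat u^\tau,D\hat u^\tau,\hat u^\tau,x,\frac{x_0}\varepsilon+\frac{x-x_0}\tau\Big)=0\ \text{ in }\Omega,\qquad\hat u^\tau=g\ \text{ on }\partial\Omega .$$
Then $\hat u^\varepsilon=u^\varepsilon$. After moving the origin to $x_0$, this is problem (1.1) with period $\tau$ for a fixed translate of $F$. Translations preserve (F1)–(F4), and a translation in $y$ does not change the effective operator. Hence $\hat u^\tau\to\bar u$ as $\tau\to0$, and Proposition 7.1 gives
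$$|u^\varepsilon(x_0)-\bar u(x_0)|\le\int_0^\varepsilon|\partial_\tau\hat u^\tau(x_0)|\,d\tau\le C\varepsilon .$$
The constant is independent of $x_0$.

For general $F$, let $F_j$ be mollifications of $F$ in all variables. For large $j$ they satisfy (F1)–(F4) with $K,K_0$ replaced by $2K,2K_0$. They are independent of $p$ if $F$ is. The corresponding solutions therefore satisfy $\|u_j^\varepsilon-\bar u_j\|_\infty\le C\varepsilon$, with $C$ independent of $j$.

Fix $\varepsilon$. Since $u^\varepsilon\in C^2(\bar\Omega)$ and $F_j\to F$ locally uniformly, $u^\varepsilon$ solves the equation for $F_j$ with an error tending uniformly to zero. By the maximum principle, $u_j^\varepsilon\to u^\varepsilon$ uniformly.

Inserting a $C^2$ corrector of $F$ into the cell problem for $F_j$ shows in the same way that $\bar F_j\to\bar F$ pointwise. The convergence is locally uniform by (F1) and (F2). Since $\bar u\in C^2(\bar\Omega)$, it follows that $\bar u_j\to\bar u$ uniformly. Letting $j\to\infty$ completes the proof. ∎

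**Proof of Corollary 2.** By comparison with constants, $|u^\varepsilon|,|\bar u|\le K$. By (B), both solutions are classical, and $\|\bar u\|_{C^{2,\bar\alpha}(\bar B_1(x_0))}\le C$ uniformly in $x_0$. Put $S=\|u^\varepsilon-\bar u\|_{L^\infty(\mathbb R^n)}$.

Let $\hat u$ solve (1.1) in $B_1(x_0)$ with boundary data $\bar u$. Theorem 1 gives $|\hat u-\bar u|\le C\varepsilon$, uniformly in $x_0$.

The difference $u^\varepsilon-\hat u$ is bounded by $S$ on $\partial B_1(x_0)$. It solves a linear uniformly elliptic equation with drift bounded by $K$ and zeroth-order coefficient at most $-1$. With $\theta=(1+2n\Lambda+2K)^{-1}$, the function $S(1-\theta+\theta|x-x_0|^2)$ is a supersolution of that equation. Hence
$$|u^\varepsilon(x_0)-\bar u(x_0)|\le C\varepsilon+(1-\theta)S .$$
Taking the supremum over $x_0$ gives $S\le C\varepsilon/\theta$. ∎
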